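\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\q}{\mathfrak q}
\newcommand{\HC}{\mathcal{HC}}
\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\bS}{\mathbb S}
\newcommand{\bE}{\mathbf E}
\newcommand{\bH}{\mathbf H}
\newcommand{\F}{\mathcal F}
\newcommand{\bim}{\text{-}\mathrm{bimod}}
\newcommand{\ot}{\otimes}
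\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\ol}{\overline}

\title{Weil representations for Langlands functoriality of complex groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f:H^\vee\to G^\vee$ be a homomorphism between the Langlands duals of two complex reductive groups. We show that the functorial lift along $f$ is realized by a functor on Harish-Chandra bimodules, which is essentially determined by its compatibility with Kostant-Whittaker reduction. If $\ker f$ is central, the representation of $G\times H$ that defines this functor satisfies Howe duality. If moreover $\ker f$ is finite and $H^\vee$ acts on $\g^\vee/\h^\vee$ with finite kernel, this representation is unitary and obeys a local Rallis inner product formula involving $L(1,\g^\vee/\h^\vee)$.

For subgroups of maximal rank we obtain a braided monoidal Jordan decomposition for arbitrary equivariant $D$-modules on the group.
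\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Main results}

Let $G$ be a connected complex reductive group with Lie algebra $\g$, maximal torus $T$, Weyl group $W$, character lattice $X$ and root lattice $Q$. We identify $\ft^*=X\ot\C$ with the Lie algebra of the dual torus. Thus roots and weights of $G^\vee$, always denoted $\beta$, are linear functions on $\ft^*$. Put $U=U\g$ and $S=\mathcal O(\ft^*)$, and let $Z=S^W$ be the center of $U$. Objects attached to a second group $H$ carry an index $H$ when confusion is possible.

\subsection{Functoriality for Harish-Chandra bimodules}
Let $\HC_G$ be the category of all Harish-Chandra $U$-bimodules. Its objects of finite length are the Harish-Chandra modules of $G$, viewed as a real Lie group. A Langlands parameter is a $W$-orbit of pairs $\ph=(\la,\mu)\in\ft^*\times X$; it stands for the homomorphism $\C^\times\to G^\vee$, $z\mapsto z^\la\bar z^{\la-\mu}$. Attached to $\ph$ are a standard module $\Delta(\ph)$ and its simple quotient $L(\ph)$.

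Fix a homomorphism $f:H^\vee\to G^\vee$ that respects the maximal tori. It induces maps $\ft_H^*\to\ft^*$ and $Z\to Z_H$, and the functorial lift $L(\ph)\mapsto L(f\ph)$. This lift is defined through the classification and does not relate the two representations themselves. For a few classical $f$ much more is true: the lift is the theta correspondence, whose kernel is the Weil representation \cite{Ho}, \cite{AB}. Finding explicit constructions of the lift for general $f$ is one of the aims of \cite{BK}. In this direction, Gannon and Ginzburg \cite[\S1.4]{GG} constructed a transfer along any $f$ for very central $D$-modules.

We show that, over $\C$, the main theorems on the theta correspondence hold for general $f$.

For a finite dimensional representation $V$ of $G$, let $P_V=U\ot V$ be the free bimodule. Let $\kappa:\HC_G\to Z\bim$ be Kostant-Whittaker reduction. This functor is exact and monoidal and commutes with direct sums \cite[\S3.2]{GG}. For representations $V$ of $G$ and $V'$ of $H$ put
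\[B(V,V')=\Hom_{Z\bim}(\kappa P_V,\kappa P_{V'}).\]
Free bimodules are compact projective generators. So there is a unique functor $\Theta_f:\HC_H\to\HC_G$ that commutes with colimits and satisfies, naturally in $P_V$ and $P_{V'}$,
\begin{equation}\label{def}
\Hom(P_V,\Theta_fP_{V'})=B(V,V').
\end{equation}

\begin{Theorem}\label{A}
Let $f$ be an arbitrary homomorphism.

{\rm(i)} There is an isomorphism $\kappa\circ\Theta_f\cong\kappa$ of functors to $Z$-bimodules.

{\rm(ii)} For every $\ph$ one has $\Theta_f\Delta(\ph)\cong\Delta(f\ph)$, and $L_i\Theta_f\,\Delta(\ph)=0$ for $i>0$.

{\rm(iii)} For composable homomorphisms, $\Theta_g\circ\Theta_f\cong\Theta_{gf}$.

{\rm(iv)} Let $\Theta$ be a linear functor that commutes with colimits and satisfies {\rm(i)} and {\rm(ii)}. Then there is a morphism $\Theta\to\Theta_f$ which is invertible on all bimodules of finite length.
\end{Theorem}

The functor $\Theta_f$ is linear over both actions of $Z$. A very central $D$-module $U\ot_ZE$ and its transfer $U\h\ot_ZE$ both act on bimodules by $(-)\ot_ZE$. Hence $\Theta_f$ intertwines convolution with a very central $D$-module and convolution with its transfer.

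\subsection{Howe duality}
The kernel of $\Theta_f$ is the following sum over irreducible $V$ and $V'$:
\[A_f=\bigoplus\nolimits_{V,V'}V\ot B(V,V')\ot V'^*.\]
Tensor product of bimodule maps makes $A_f$ an associative algebra with a Hamiltonian action of $G\times H$, see \S\ref{conv}. In particular, $A_f\in\HC_{G\times H}$. We regard it as the Weil representation attached to $f$. For $f=\mathrm{id}$ it is $D(G)$ \cite{GG}. For the inclusion of a maximal torus it is the algebra of differential operators on the base affine space \cite{GK}. If moreover $G=SL_2$, this is the Harish-Chandra module of the usual Weil representation on $L^2(\C^2)$.

Write $M^\vee$ for the contragredient of $M$.

\begin{Theorem}[Howe duality]\label{B}
Assume that the kernel of $f$ is central.

{\rm(i)} For all parameters $\psi$ of $G$ and $\ph$ of $H$,
\[\dim\Hom_{\HC_{G\times H}}\big(A_f,\,L(\psi)\boxtimes L(\ph)^\vee\big)=
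\begin{cases}1&\text{if }\psi=f\ph,\\0&\text{otherwise.}\end{cases}\]

{\rm(ii)} The bimodule $L(\psi)$ is a quotient of $A_f$ in $\HC_G$ if and only if it is a functorial lift from $H$.
\end{Theorem}

No temperedness, genericity or integrality is assumed. The theorem covers, for instance, all symmetric powers $GL_2\to GL_{n+1}$, $n\ge1$, all tensor products $GL_n\times GL_m\to GL_{nm}$, and all reductive subgroups of exceptional groups.

\subsection{Unitarity and the inner product formula}
Suppose that $f$ has finite kernel, and let $\q=\g^\vee/\h^\vee$, a self-dual representation of $H^\vee$. For a parameter $\ph=(\la,\mu)$ of $H$ put
\[\Lambda(\ph)=\prod_{\beta\in\mathrm{wt}(\q)}\Gamma\big(1+\beta(\la)+\max(0,-\beta(\mu))\big),\]
where weights are counted with multiplicity. Up to a positive factor depending only on $\mu$, this is the local $L$-value $L(1,\ph,\q)$.

Let $\delta$ be the product of the positive roots of $H^\vee$. Tempered parameters have the form $(\mu/2+i\sigma,\mu)$ with $\sigma\in X_H\ot\mathbb R$, and the Plancherel measure of $H$ is $d\ph=|\delta(\mu/2+i\sigma)|^2d\sigma$.

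Let $a\mapsto a^\natural$ be the projection of $A_f$ onto $A_f^{G\times H}=B(\C,\C)=Z_H$. Define
\begin{equation}\label{trace}
\Tr(a)=\int_{X_H\ot\mathbb R}a^\natural(i\sigma)\,\Lambda(i\sigma,0)\,|\delta(i\sigma)|^2\,d\sigma .
\end{equation}

\begin{Theorem}\label{Cthm}
Assume that $f$ has finite kernel and that $H^\vee$ acts on $\q$ with finite kernel. There is an antilinear algebra automorphism $\rho$ of $A_f$, extending the conjugations of $\g$ and $\h$ with respect to compact forms, such that the following holds.

{\rm(i)} The form $(a,a')=\Tr(a\,\rho(a'))$ is Hermitian and positive definite, and $(xa,a')=(a,a'\rho(x))$ for all $x\in A_f$. In particular, $A_f$ is a unitary Harish-Chandra bimodule for $G\times H$.

{\rm(ii)} There are canonical morphisms $A_f\to\Delta(f\ph)\boxtimes\Delta(\ph)^\vee$, $a\mapsto a_\ph$, and
\[(a,a')=\int_{\ph\ \mathrm{tempered}}(a_\ph,a'_\ph)\,\Lambda(\ph)\,d\ph .\]
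The invariant inner product under the integral is normalized on the minimal $G\times H$-type, independently of $\la$.

{\rm(iii)} These morphisms identify the Hilbert space completion of $A_f$ with
\[\int^\oplus_{\ph\ \mathrm{tempered}}L(f\ph)\boxtimes L(\ph)^\vee\,d\ph .\]
\end{Theorem}

The hypothesis makes \eqref{trace} converge. It holds for every proper connected reductive subgroup of a simple group $G^\vee$. Indeed, the kernel of the action of $\h^\vee$ on $\q$ is an ideal of $\g^\vee$. For $SO_{2n}\subset SO_{2n+1}$ the representation $\q$ is the standard one, whose $L$-function is the one in the Rallis inner product formula, cf.\ \cite{Sa}.

\subsection{Jordan decomposition for equivariant $D$-modules}
Now let $f$ be the inclusion of a subgroup of maximal rank, and let $\Sigma\subset Z_H$ be the multiplicative set generated by the elements $\prod_{\beta\in\mathrm{wt}(\q)}(\beta-n)$, $n\in\mathbb Z$. These localizations cover all infinitesimal characters: no element of $\Sigma$ vanishes at $\la$ if $H^\vee$ is the connected centralizer of $\exp(2\pi i\la)$.

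Let $\HC_H^\Sigma\subset\HC_H$ consist of the bimodules on which $\Sigma$ acts invertibly on the left. A module over a commutative algebra in a braided category is called \emph{local} if its action map is unchanged by the double braiding.

\begin{Theorem}\label{D}
{\rm(i)} The bimodule $\mathbf A=U\ot_Z\Sigma^{-1}Z_H$ is a very central $D$-module, and it is a commutative algebra in the braided category of $\mathrm{Ad}\,G$-equivariant $D(G)$-modules.

{\rm(ii)} The functor $\Theta_f$ gives a monoidal equivalence between $\HC_H^\Sigma$ and the category of $\mathbf A$-modules in $\HC_G$.

{\rm(iii)} It gives a braided monoidal equivalence between equivariant $D(H)$-modules on which $\Sigma$ acts invertibly and local $\mathbf A$-modules in the category of equivariant $D(G)$-modules.
\end{Theorem}

No holonomicity or finiteness over the center is required.

\begin{Remark}[Comparison with earlier work]
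The algebra $A_f$ is not new. Its classical limit goes back to V.~Lafforgue \cite{La} and belongs to the theory of ring objects of \cite{BFN}. Ginzburg \cite[Theorem 2.1.2]{Gi} proved that this limit governs functoriality of derived Satake and is compatible with composition. He also wrote down the quantization and noted that his results have quantum versions. So Theorem \ref{A}(i),(iii) should be regarded as quantum forms of his results, and Proposition \ref{S}(iii) is a variant of \cite[Theorem 1.1.1]{Gi}.

The new results are Theorem \ref{A}(ii),(iv) and Theorems \ref{B}, \ref{Cthm} and \ref{D}. The dictionary between standard modules and extensions of sheaves from orbits follows ideas of Soergel \cite{So} and Kato \cite{Ka}. Formula \eqref{trace} was suggested by sphere partition functions in gauge theory, for which positivity is a physical prediction \cite{Ga}. The contour shift in \S\ref{end} is modelled on the rank one arguments of \cite{EKRS}. Theorem \ref{D} is a version in families of the endoscopic equivalences that Lusztig and Yun \cite{LY} established for a fixed monodromy. For $H=T$, see \cite{KS}.
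\end{Remark}

\begin{Remark}
We treat only complex groups. Also, we do not prove here that $A_f$ is the oscillator representation when $f$ comes from a classical dual pair.
\end{Remark}

\subsection{Outline}
Section \ref{sec2} describes standard modules in terms of the affine Grassmannian. Theorems \ref{A} and \ref{B} are deduced in Section \ref{sec3}. Section \ref{sec4} proves Theorem \ref{Cthm}; the main point is the computation of an Euler class and of a phase in Lemma \ref{euler}. Theorem \ref{D} is proved in Section \ref{sec5}.

\section{Standard modules and the affine Grassmannian}\label{sec2}

\subsection{Conventions}\label{conv}
We write $V^\mu$ for the irreducible representation with extreme weight $\mu$, and $V_\mu$ for the $\mu$-weight space of $V$. The set $X/W$ carries the dominance order. \emph{Generic} means outside a countable union of proper subvarieties.

The assignment $M\mapsto\Hom(-,M)$ identifies $\HC_G$ with the category of contravariant linear functors on free bimodules. One recovers $M$ as $\bigoplus_VV\ot\Hom(P_V,M)$. Dually, $\Phi\mapsto\bigoplus_V\Phi(P_V)\ot V^*$ identifies covariant functors with $\HC_G$, and $\Hom(-,M)^*$ goes to $M^\vee$. In the first case the left and right actions of $\g$ come from tensoring, on the left and on the right, with the tautological morphism $P_\g\to U$. In the second case they come from the negative of the tautological morphism $U\to P_{\g^*}$.

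Applied to $B(-,-)$, this makes $A_f$ an object of $\HC_{G\times H}$, and it gives
\begin{equation}\label{kernel}
\Hom(A_f,N\boxtimes M^\vee)=\Hom(\Theta_fM,N)
\end{equation}
for $M$ of finite length. The symbol $v\ot b\ot\xi\in A_f$ makes sense for reducible $V,V'$ as well, and the product is
\[(v_1\ot b_1\ot\xi_1)(v_2\ot b_2\ot\xi_2)=(v_1\ot v_2)\ot(b_1\ot b_2)\ot(\xi_1\ot\xi_2).\]
By the description above, the left and right actions of $\g\oplus\h$ are multiplications by elements of $A_f$.

We use Zhelobenko's classification in the following form, see \cite{Du}. The principal series $I(\la,\mu)$ is a bimodule of finite length, whose structure depends polynomially on $\la$. Its left and right central characters are $\la$ and $\la-\mu$, and an irreducible $V$ occurs in it with multiplicity $\dim V_\mu$. Its constituent containing $V^\mu$ is $L(\la,\mu)$. This gives a bijection between parameters and simple bimodules. For a suitable representative of $\ph$, the principal series is generated by $V^\mu$; it is then the standard module $\Delta(\ph)$. The principal series is unitary if $\operatorname{Re}\la=\mu/2$. Finally,
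\begin{equation}\label{irr}
\parbox{0.85\textwidth}{$I(\la,\mu)$ is simple unless, for some root $\beta$, the numbers $\beta(\la)$ and $\beta(\la-\mu)$ are nonzero integers of the same sign.}
\end{equation}

\subsection{The Satake equivalence}
Complexes on $\Gr=\Gr_{G^\vee}$ and their cohomology are equivariant for $G^\vee(\C[\![t]\!])\rtimes\mathbb G_m$. Let $\hbar$ be the parameter of loop rotation. Put
\[\bE(\mathcal E,\F)=\Ext^\bullet(\mathcal E,\F)/(\hbar-1),\qquad \bH(\F)=H^\bullet(\F)/(\hbar-1).\]
Setting $\hbar=1$ is an exact operation on graded $\C[\hbar]$-modules. The space $\bH(\F)$ is a $Z$-bimodule.

Let $j_\mu:O_\mu\to\Gr$ be the orbit of $t^\mu$. Then $H^\bullet(O_\mu)=R_\mu[\hbar]$, where $R_\mu=S^{W_\mu}$. We normalize signs so that $z\in Z$ acts on this ring by $z(\la)$ on the left and by $z(\la-\hbar\mu)$ on the right. The tangent weights of $O_\mu$ at $t^\mu$ are then $\beta-n\hbar$, for roots $\beta$ and $0\le n<\beta(\mu)$.

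A complex is \emph{$*$-even}, resp.\ \emph{$!$-even}, if its $*$-restrictions, resp.\ $!$-restrictions, to orbits have only even cohomology sheaves. These restrictions are then sums of even shifts of the constant sheaf. Let $\IC_V$ be the Satake sheaf of $V$, and let $I_V$ be obtained from it by shifting by one on the components with odd dimensional orbits. By \cite{Lu}, the complex $I_V$ is both $*$-even and $!$-even, and
\[\St_\mu(V)=\bH(j_\mu^*I_V)\]
is a free $R_\mu$-module of rank $\dim V_\mu$.

Bezrukavnikov and Finkelberg \cite[Theorems 2, 5 and their proofs]{BF} give natural isomorphisms
\begin{equation}\label{BF}
\Hom(P_{V_1},P_{V_2})=\bE(I_{V_1},I_{V_2}),\qquad \kappa P_V=\bH(I_V).
\end{equation}
They respect compositions, monoidal structures and $Z$-bimodule structures, and $\kappa$ is faithful on free bimodules. All of this holds over $\C[\hbar]$ for asymptotic bimodules. These results are stated for semisimple groups; the reductive case follows by passing to an isogenous product with a torus. By faithfulness, the two actions of $Z$ on $P_V$ correspond to cup products on $I_V$.

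\begin{Lemma}\label{stalk}
The following holds, also before setting $\hbar=1$.

{\rm(i)} The left $Z$-module $\kappa P_V$ is free of finite rank. The restriction $\kappa P_V\to\bigoplus_{\mu\in X/W}\St_\mu(V)$ is injective and has torsion cokernel. Hence the right action of $z\in Z$ has characteristic polynomial $\prod_{\eta\in X}(x-z(\la-\eta))^{\dim V_\eta}$ at $\hbar=1$.

{\rm(ii)} For every $\mu$, the map $R_\mu\ot_Z\kappa P_V\to\St_\mu(V)$ is surjective.
\end{Lemma}

\begin{proof}
Part (i) is equivariant formality together with the localization theorem.

For (ii), extend scalars to $S$, which amounts to using $T^\vee\times\mathbb G_m$-equivariance. By the graded Nakayama lemma we may then forget the equivariance. In the support $Y$ of $\IC_V$, the point $t^\mu$ has an open neighborhood $Y_0$ contracted to it by a one-parameter subgroup. So $H^k(Y_0,\IC_V)$ is the cohomology of the stalk, and it is pure of weight $k$. The group $H^{k+1}_{Y\setminus Y_0}(\IC_V)$ has weights at least $k+1$. The connecting map therefore vanishes, and restriction from $Y$ to $Y_0$ is surjective.
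\end{proof}

\subsection{Bimodules attached to $!$-even complexes}
We also write $f$ for the induced map of affine Grassmannians. For a complex $\F$ on $\Gr_{H^\vee}$ with finite dimensional support, define $\bS_f(\F)\in\HC_G$ by
\[\Hom(P_V,\bS_f\F)=\bE(f^*I_V,\F).\]
For $f=\mathrm{id}$ we write $\bS$; thus $\bS(I_V)=P_V$. Put $\Delta_\mu=\bS(j_{\mu*}\C)$. Then
\begin{equation}\label{delta}
\Hom(P_V,\Delta_\mu)=\Hom_{R_\mu}(\St_\mu(V),R_\mu).
\end{equation}
So $\Delta_\mu$ is free over $R_\mu$, and $Z\ot Z$ acts on it through $R_\mu$.

Let $\F$ be $!$-even, let $O_\mu$ be open in its support, and let $i$ be the inclusion of the rest of the support. All terms of the triangle
\begin{equation}\label{tri}
i_*i^!\F\to\F\to j_{\mu*}j_\mu^*\F
\end{equation}
are $!$-even. The last one is a sum of even shifts of $j_{\mu*}\C$.

\begin{Proposition}\label{S}
Let $\F$ be a $!$-even complex on $\Gr_{H^\vee}$.

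{\rm(i)} The functors $\bS_f$ and $\bH$ take \eqref{tri} to short exact sequences.

{\rm(ii)} One has $\bS_f(j_{\mu*}\C)=\Delta_{f\mu}\ot_{R_{f\mu}}R^H_\mu$.

{\rm(iii)} Taking cohomology gives a bijection $\Hom(P_V,\bS_f\F)\to\Hom_{Z\bim}(\kappa P_V,\bH(\F))$. In particular, $\Theta_fP_{V'}=\bS_f(I_{V'})$.
\end{Proposition}

\begin{proof}
There are no odd extensions from a $*$-even complex to a $!$-even one \cite[Proposition 2.6]{JMW}. Both $f^*I_V$ and the constant sheaf are $*$-even, which gives (i).

Put $\nu=f\mu$ and $R=R^H_\mu$. The map $f$ sends $O^H_\mu$ to $O_\nu$, and $j_\nu^*I_V$ is a sum of shifted constant sheaves. So $\bE(f^*I_V,j_{\mu*}\C)=\Hom_{R_\nu}(\St_\nu(V),R)$, which is (ii).

By (i) and the five lemma, it is enough to prove (iii) for $\F=j_{\mu*}\C$. The map in question is then the $R$-linear dual of
\[R\ot_{Z\ot Z}\kappa P_V\longrightarrow R\ot_{R_\nu}\St_\nu(V).\]
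This map is surjective by Lemma \ref{stalk}(ii). It remains to see that its kernel is torsion, that is, that its source has rank at most $\dim V_\nu$.

By Lemma \ref{stalk}(i), this rank is at most $\sum\dim V_\eta$, summed over those $\eta$ for which $f\la-\eta\in W(f\la-\nu)$ for all $\la\in\ft_H^*$. For such an $\eta$, a single $w\in W$ satisfies $w(f\la-\nu)=f\la-\eta$ for all $\la$. Then $w\nu=\eta$, and $w$ fixes $f(\ft^*_H)$ pointwise. Since $\nu\in f(\ft_H^*)$, we get $\eta=\nu$.
\end{proof}

\subsection{Standard modules}
Let $\C_\la$ be the one-dimensional module given by evaluation at $\la$.

\begin{Proposition}\label{std}
There is an isomorphism $\Delta_\mu\ot_{R_\mu}\C_\la\cong\Delta(\la,\mu)$.
\end{Proposition}

\begin{proof}
By Proposition \ref{S}(i), $\Delta_\mu$ is a quotient of $P_{V^\mu}$, and the kernel is filtered by bimodules $\Delta_\eta$ with $\eta<\mu$. Each $\Delta_\eta$ is generated by $V^\eta$. Therefore
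\begin{equation}\label{low}
\Hom(\Delta_\mu,M)=\Hom_G(V^\mu,M)\quad\text{if $M$ contains no $V^\eta$ with $\eta<\mu$.}
\end{equation}
Apply this to the family $\mathbf I$ of all $I(\la,\mu)$, which is a bimodule with a commuting action of $S$. We get $\Hom(\Delta_\mu,\mathbf I)=S$. So $R_\mu$ acts on this space through a homomorphism $p:R_\mu\to S$ of $Z\ot Z$-algebras.

An element of $W$ that fixes all the functions $z(\la-\mu)$ must fix $\mu$. By Galois theory, the image of $Z\ot Z$ in $R_\mu$ has the same fraction field as $R_\mu$. Hence $p$ is the inclusion.

We obtain a map $\Delta_\mu\ot_{R_\mu}\C_\la\to I(\la,\mu)$ which is bijective on $V^\mu$. Its source depends only on the $W$-orbit of $(\la,\mu)$. For the representative giving the standard module, the map is surjective. By \eqref{delta}, both sides have the same finite $G$-multiplicities, so it is bijective.
\end{proof}

\section{Proofs of Theorems \ref{A} and \ref{B}}\label{sec3}

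\subsection{Composition}
Let $g:G^\vee\to K^\vee$ be a second homomorphism. The pairings
\[\bE(g^*I_{V''},I_V)\ot\bE(f^*I_V,\F)\to\bE(f^*g^*I_{V''},\F),\qquad x\ot y\mapsto y\circ f^*x,\]
define a natural morphism $c_\F:\Theta_g(\bS_f\F)\to\bS_{gf}\F$.

\begin{Proposition}\label{comp}
{\rm(i)} If $\F$ is $!$-even, then $c_\F$ is an isomorphism and $L_i\Theta_g(\bS_f\F)=0$ for $i>0$.

{\rm(ii)} For any $R_\nu$-module $E$ one has $\Theta_g(\Delta_\nu\ot_{R_\nu}E)=\Delta_{g\nu}\ot_{R_{g\nu}}E$, and the higher derived functors vanish on $\Delta_\nu\ot_{R_\nu}E$.
\end{Proposition}

\begin{proof}
Consider a triangle \eqref{tri}. By Proposition \ref{S}(i) and the long exact sequence of derived functors, if (i) holds for its first term and for one other term, then it holds for all three.

First let $f=\mathrm{id}$, and use induction on the support. Let $O_\nu$ be open in the support of $\F$. Statement (i) holds for $I_{V^\nu}$ by Proposition \ref{S}(iii). The triangle for $I_{V^\nu}$ gives (i) for $j_{\nu*}\C$. The triangle for $\F$ then gives it for $\F$.

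Together with Proposition \ref{S}(ii), this proves (ii) for free $E$. In general, take a free resolution of $E$. It stays exact after tensoring with $\Delta_\nu$ over $R_\nu$, and also after tensoring with $\Delta_{g\nu}$ over $R_{g\nu}$, since these modules are free. This proves (ii).

For general $f$, part (ii) with $E=R_\mu^H$ is statement (i) for $j_{\mu*}\C$. The triangles \eqref{tri} finish the proof.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Part (ii) follows from Propositions \ref{std} and \ref{comp}(ii). Part (iii) is Proposition \ref{comp}(i) for $\F=I_{V'}$.

If $K$ is the trivial group, then $\Theta_g=\kappa$ and $\bS_{gf}=\bH$. So for $!$-even $\F$ we have
\begin{equation}\label{kap}
\kappa(\bS_f\F)\cong\bH(\F).
\end{equation}
The composite of \eqref{kap} with $\kappa(y)$, for $y:P_V\to\bS_f\F$, is the bimodule map attached to $y$ in Proposition \ref{S}(iii). Hence \eqref{kap} is a map of $Z$-bimodules, and (i) follows. We also see that $\kappa\Delta_\mu=R_\mu$ and $\kappa\Delta(\ph)=\C$.

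Let $\Theta$ be as in (iv). The maps
\[\Hom(P_V,\Theta P_{V'})\to\Hom_{Z\bim}(\kappa P_V,\kappa\Theta P_{V'})=B(V,V')\]
define a morphism $u:\Theta\to\Theta_f$ compatible with the isomorphisms in (i). On $\Delta(\ph)$, the morphism $u$ is an endomorphism of $\Delta(f\ph)$. It is nonzero because $\kappa(u)$ is invertible. A standard module is generated by a $G$-type of multiplicity one, so this endomorphism is a nonzero scalar. Thus $u$ induces an isomorphism of all left derived functors on standard modules.

The constituents of the kernel of $\Delta(\ph)\to L(\ph)$ have the same central characters as $L(\ph)$ and strictly larger minimal type. Only finitely many simple bimodules have given central characters. By descending induction, the derived functors agree on all simple bimodules, and hence on all bimodules of finite length. \qed

\subsection{Proof of Theorem \ref{B}}
Let $\ph=(\la,\mu)$ with $\mu$ dominant. The bimodule $\Theta_fL(\ph)$ is a quotient of $\Delta(f\ph)$. In view of \eqref{kernel}, part (i) says exactly that this quotient is nonzero.

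Let $M$ be the kernel of $\Delta(\ph)\to L(\ph)$. Its constituents are of the form $L(\la',\mu')$ with $\mu'$ dominant and $\mu'>\mu$. So $\Theta_fM$ has a finite filtration by quotients of the modules $\Delta(f\la',f\mu')$.

Choose a $W$-invariant Euclidean form on $X\ot\mathbb R$, and let $q$ be its pullback to $X_H\ot\mathbb R$. The form $q$ is $W_H$-invariant. It is positive definite on the span of $Q_H$, because $\ker f$ is central. Hence
\[q(\mu',\mu')-q(\mu,\mu)=q(\mu'-\mu,\mu'-\mu)+2q(\mu'-\mu,\mu)>0.\]
So $f\mu'$ is not a weight of $V^{f\mu}$, and $V^{f\mu}$ does not occur in $\Theta_fM$. It therefore survives in the cokernel $\Theta_fL(\ph)$ of $\Theta_fM\to\Delta(f\ph)$. This proves (i) and the `if' part of (ii).

As an object of $\HC_G$, the algebra $A_f$ is a sum of bimodules $\Theta_fP_{V'}$. Each of them has a finite filtration with subquotients $\Delta_{f\mu}\ot_{R_{f\mu}}R^H_\mu$. A simple quotient $L(\psi)$ of $A_f$ is a quotient of one of these, so $\psi=(\la,f\mu)$ for some $\la\in\ft^*$. Applying $\Hom(\Delta_{f\mu},-)$ and \eqref{low}, we get a nonzero $R_{f\mu}$-linear map $R^H_\mu\to\C_\la$. Thus $\psi$ lies in the image of $\operatorname{Spec}R_\mu^H$. \qed

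\section{Proof of Theorem \ref{Cthm}}\label{sec4}

\subsection{Spectral components}
For $\ph=(\la,\mu)$ put
\[K_V(\ph)=\St_\mu(V)\ot_{R_\mu}\C_\la=\Hom(P_V,\Delta(\ph))^*.\]
We fix bases of the $R_\mu$-modules $\St_\mu(V)$. This gives a meaning to polynomial dependence on $\la$, and it identifies $K_{V^\mu}(\ph)$ with $\C$. Restriction gives a bimodule map $r_\ph:\kappa P_V\to K_V(\ph)$. By Lemma \ref{stalk}(i), for generic $\la$,
\begin{equation}\label{gen}
\C_\la\ot_Z\kappa P_V=\bigoplus\nolimits_{\mu\in X}K_V(\la,\mu).
\end{equation}
The right central characters $\la-\mu$ of the summands are pairwise distinct.

Now let $\ph=(\la,\mu)$ be a parameter of $H$, and let $b\in B(V,V')$. By Proposition \ref{S}(iii), the composite $\kappa P_V\to\kappa P_{V'}\to\St_\mu(V')$ comes from a unique $R_{f\mu}$-linear map $\St_{f\mu}(V)\to\St_\mu(V')$. Lemma \ref{stalk}(i) for $H$ shows that the resulting map
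\begin{equation}\label{cond}
B(V,V')\to\bigoplus\nolimits_{\mu\in X_H/W_H}\Hom_{R_{f\mu}}(\St_{f\mu}(V),\St_\mu(V'))
\end{equation}
is injective, and that its cokernel is killed by some nonzero $d\in Z_H$.

Specializing at $\la$ gives maps $b_\ph:K_V(f\ph)\to K_{V'}(\ph)$, natural in $P_V$ and $P_{V'}$. By \S\ref{conv}, they define a morphism of bimodules
\[A_f\to\Pi(\ph):=\Delta(f\ph)\boxtimes\Delta(\ph)^\vee,\qquad a\mapsto a_\ph .\]
For fixed $a$, the element $a_\ph$ is polynomial in $\la$ and vanishes for all but finitely many $\mu$. For generic $\la$, the map $A_f\to\bigoplus_{\mu\in X_H}\Pi(\la,\mu)$ is surjective, by \eqref{cond}.

\subsection{Complex conjugation}\label{conj}
Let $\rho$ be the antiholomorphic involution of $G$ that fixes a maximal compact subgroup and preserves $T$. It acts antilinearly on $U$, and on $\ft^*$ it acts by $\la\mapsto-\bar\la$. A sesquilinear pairing between bimodules is called \emph{invariant} if
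\[(\xi x,y)=(x,y\rho(\xi)),\qquad (x\xi,y)=(x,\rho(\xi)y)\qquad(\xi\in\g).\]
This is invariance under the Lie algebra of the real group $G$.

For a representation, a $U$-bimodule or a $Z$-bimodule $M$, let $\ol M$ be the conjugate vector space with the actions twisted by $\rho$. Then $\ol{P_V}=P_{\ol V}$ and $\ol V\cong V^*$.

Let $(N,\chi)$ be the maximal unipotent subgroup and the nondegenerate character that define $\kappa$. Choose $n_0\in G$ conjugating $\rho(N,\chi)$ to $(N,\chi)$. This gives a monoidal isomorphism
\[\iota:\ol{\kappa M}\cong\kappa\ol M,\]
which we use as an identification. Applying $\iota$ twice gives the action of $n_0\rho(n_0)$. This element preserves $(N,\chi)$, so it lies in the product of $N$ and the center. Hence it acts on $\kappa P_{V^\mu}$ by a scalar which, as a function of $\mu$, is a character of $X/Q$.

Make the same choices for $H$. The map $Z\to Z_H$ commutes with $\rho$. So $b\in B(V,V')$ has a conjugate $\bar b\in B(\ol V,\ol{V'})$, and
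\[\rho(v\ot b\ot\xi)=\bar v\ot\bar b\ot\bar\xi\]
is an antilinear algebra automorphism of $A_f$ extending $\rho$ on $\g\oplus\h$. In \S\ref{end} we will compose it with the action of a central element of $H$.

\subsection{An Euler class}
Give each irreducible $V$ an inner product invariant under the compact form. For an orthonormal basis, let $\omega_V=\sum v_i\ot\bar v_i\in(V\ot\ol V)^G$. Applying $\kappa$, we get an element $\Omega_V\in\kappa P_V\ot_Z\ol{\kappa P_V}$.

For $\ph=(\la,\mu)$ put $\ph^\dagger=(\mu-\bar\la,\mu)$. Thus $\ph^\dagger=\ph$ for tempered $\ph$. The right central character of $K_V(\ph)$ equals the left central character of $\ol{K_V(\ph^\dagger)}$. So $\Omega_V$ has a well-defined image
\[\Omega_V(\ph)\in K_V(\ph)\ot\ol{K_V(\ph^\dagger)},\]
which is polynomial in $\la$. With $\beta$ running over the roots of $G^\vee$, put
\[\gamma_\mu(\la)=\prod_{\beta(\mu)>0}\ \prod_{n=1}^{\beta(\mu)}(n-\beta(\la)).\]

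\begin{Lemma}\label{euler}
For $V=V^\mu$ one has $\Omega_V(\la,\mu)=c_\mu\gamma_\mu(\la)$ with $c_\mu\in\C^\times$. The function $\mu\mapsto c_\mu/|c_\mu|$ is a character of $X/Q$.
\end{Lemma}

\begin{proof}
We work over $\C[\hbar]$, with $\rho(\hbar)=\hbar$ and $\ph^\dagger=(\hbar\mu-\bar\la,\mu)$.

\emph{The formula.} The conjugate of restriction to $t^\mu$, and restriction to $t^{-\mu}$, are two linear forms on the $S[\hbar]$-module $S\ot_Z\kappa P_{\ol V}$. They transform by the same right central character, which generically has multiplicity one. Both are surjective by Lemma \ref{stalk}(ii). So they differ by a nonzero constant.

Up to this constant, $\Omega_V(\la,\mu)$ can therefore be computed on the convolution variety. The morphism $\IC_\C\to\IC_V\star\IC_{\ol V}$ given by $\omega_V$ is a cohomology class of degree zero of the twisted product of $\IC_V$ and $\IC_{\ol V}$, supported on the fiber over $t^0$. We need its restriction to the fixed point $(t^\mu,t^0)$.

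This point lies in the smooth open subset $O_\mu\tilde\times O_{-\mu}$. There the fiber is a copy of $O_\mu$, of half the dimension. So the class is a constant multiple of the Thom class of the fiber, and its restriction to the point is a multiple of the Euler class of the normal space. The normal space is the tangent space to $t^\mu O_{-\mu}$ at $t^0$. Its weights are $n\hbar-\beta$ with $1\le n\le\beta(\mu)$. Hence
\begin{equation}\label{eu}
\Omega_V(\la,\mu)=c_\mu\prod_{\beta(\mu)>0}\ \prod_{n=1}^{\beta(\mu)}(n\hbar-\beta(\la)).
\end{equation}
The constant $c_\mu$ depends only on the $W$-orbit of $\mu$.

\emph{The phase.} Set $\hbar=0$. Then $\kappa P_V$ is the space of $N$-equivariant polynomial maps $s:\chi+\mathfrak n^\perp\to V$, and the monoidal structure is the pointwise tensor product. So $\Omega_V$ is the constant map $\omega_V$.

Fix a regular $\sigma\in X\ot\mathbb R$ and put $\la=-i\sigma$, so that $\rho(\la)=\la$. Choose $g\in G$ with $x=g\la\in\chi+\mathfrak n^\perp$. For $z\in Z$, the operator $(z\ot1-1\ot z)/\hbar$ acts on $s(x)$ by the element $dz(x)$ of the centralizer of $x$, cf.\ \cite[\S2.6]{BF}. On the stalk at $t^\mu$ it acts by $\langle dz(\la),\mu\rangle$. Therefore $r_{(\la,\mu)}(s)=\ell(g^{-1}s(x))$, where $\ell$ is a linear form vanishing on all weight spaces other than $V_\mu$. By Lemma \ref{stalk}(ii), $\ell\ne0$.

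The point $n_0\rho(x)=n_0\rho(g)\la$ lies in $\chi+\mathfrak n^\perp$ and is conjugate to $x$. By Kostant's theorem it is $N$-conjugate to $x$. So $u\,n_0\,\rho(g)=g\tau$ for some $u\in N$ and $\tau\in T$, neither of which depends on $\mu$. By the definition of $\iota$,
\[(\iota\bar s)(x)=u\,n_0\,\ol{s(x)}=g\tau\,\ol{g^{-1}s(x)}.\]
Since $\omega_V$ is $G$-invariant, we find
\[\Omega_V(\la,\mu)|_{\hbar=0}=(\ell\ot\bar\ell\tau^{-1})(\omega_V)=\|\ell\|^2\,\mu(\tau).\]
On the other hand, the product in \eqref{eu} becomes $\prod_{\beta(\mu)>0}(i\beta(\sigma))^{\beta(\mu)}$. This is a positive multiple of $\prod_{\beta(\sigma)>0}i^{\beta(\mu)}$. Both the last expression and $\mu(\tau)$ are multiplicative in $\mu\in X$. Hence $c_\mu\neq0$, and $c_\mu/|c_\mu|$ is a $W$-invariant character of $X$.

Passing to a finite cover of $G$ and lifting $n_0$ extends this character to a larger lattice. So we may assume that the derived group is simply connected. Every simple root of $G$ is then of the form $\varpi-w\varpi$ with $\varpi\in X$, and the character is trivial on $Q$.
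\end{proof}

\begin{Lemma}\label{pair}
There is an invariant pairing $(\ ,\ )_\ph$ between $\Delta(\ph)$ and $\Delta(\ph^\dagger)$ which is polynomial in $\la$ and restricts to the fixed inner product on $V^\mu$. It is nondegenerate if $\operatorname{Re}\la\in[0,1]\cdot\mu$, and it is positive definite if $\ph$ is tempered.
\end{Lemma}

\begin{proof}
Let $\langle x,y\rangle$ be the image of the $G$-invariant part of $x\ot\bar y\in\Delta(\ph)\ot_U\ol{\Delta(\ph^\dagger)}$ in the Kostant-Whittaker reduction of this bimodule, which is $\C$. This pairing is invariant. On the multiplicity spaces of an irreducible $V$ it is $\Omega_V(\ph)/\dim V$, so it is polynomial in $\la$.

On $V^\mu$ it is a nonzero constant multiple of $\gamma_\mu(\la)$ times the inner product. Since $V^\mu$ generates $\Delta_\mu$, invariance shows that all its matrix entries are divisible by $\gamma_\mu$. Dividing, we get $(\ ,\ )_\ph$.

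If $\operatorname{Re}\la=s\mu$ with $0\le s\le1$, then $\operatorname{Re}\beta(\la)\cdot\operatorname{Re}\beta(\la-\mu)\le0$ for all $\beta$. The same holds for $\ph^\dagger$. By \eqref{irr}, both modules are simple, so the nonzero pairing is nondegenerate. For tempered $\ph$ it is a positive multiple of the unitary structure, by Schur's lemma.
\end{proof}

\subsection{The $Z_H$-valued pairing}
Let $\ph=(\la,\mu)$ be a parameter of $H$. Take the tensor product of the pairing of Lemma \ref{pair} for $f\ph$ and the inverse of the pairing for $\ph$. This is an invariant pairing between $\Pi(\ph)$ and $\Pi(\ph^\dagger)$, again denoted $(\ ,\ )_\ph$. It is rational in $\la$, has no poles on the strip $\operatorname{Re}\la\in[0,1]\cdot\mu$, and is positive definite for tempered $\ph$.

Define $\gamma^\q_\mu$ by the same formula as $\gamma_\mu$, with $\beta$ running over the weights of $\q$.

\begin{Proposition}\label{main}
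For $a,a'\in A_f$ there is an identity of rational functions of $\la$
\[(a\,\rho(a'))^\natural(\la)=\sum_{\mu\in X_H}C_\mu\,\gamma^\q_\mu(\la)\,\frac{\delta(\la-\mu)}{\delta(\la)}\,(a_\ph,a'_{\ph^\dagger})_\ph,\qquad\ph=(\la,\mu).\]
The constants $C_\mu\in\C^\times$ are $W_H$-invariant and independent of $a,a'$, and $C_\mu/|C_\mu|$ is a character of $X_H/Q_H$.
\end{Proposition}

\begin{proof}
We may assume that $\la$ is generic. Distinct isotypic components are orthogonal on both sides. So let $a=v\ot b\ot\xi$ and $a'=v'\ot b'\ot\xi'$, with $b,b'\in B(V,V')$ and $V,V'$ irreducible. Let $\epsilon:\kappa P_{V'}\ot_{Z_H}\ol{\kappa P_{V'}}\to Z_H$ be the reduction of the inner product $V'\ot\ol{V'}\to\C$. By the definition of the product in $A_f$,
\[(a\,\rho(a'))^\natural=\frac{(v,v')\,(\xi,\xi')}{\dim V\dim V'}\ \epsilon\big((b\ot\ol{b'})\,\Omega_V\big).\]
Decompose the fiber at $\la$ of the source of $\epsilon$ by \eqref{gen}. Since $\epsilon$ is a bimodule map, it kills all summands other than the $K_{V'}(\ph)\ot\ol{K_{V'}(\ph^\dagger)}$. Write $\epsilon_\ph$ for its restriction to such a summand. Then
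\begin{equation}\label{sum}
\epsilon\big((b\ot\ol{b'})\,\Omega_V\big)(\la)=\sum_{\mu\in X_H}\epsilon_\ph\big((b_\ph\ot\ol{b'_{\ph^\dagger}})\,\Omega_V(f\ph)\big).
\end{equation}
Thus $(a\rho(a'))^\natural(\la)=\sum_\mu\{a_\ph,a'_{\ph^\dagger}\}_\ph$ for certain pairings $\{\ ,\ \}_\ph$ between $\Pi(\ph)$ and $\Pi(\ph^\dagger)$.

The left-hand side is an invariant pairing, because $\natural$ kills commutators with $\g\oplus\h$. The components $a_{(\la,\mu)}$ can be prescribed independently, so each $\{\ ,\ \}_\ph$ is invariant. For generic $\la$ the bimodules $\Pi(\ph)$ and $\Pi(\ph^\dagger)$ are simple, by \eqref{irr}. Hence $\{\ ,\ \}_\ph$ is a scalar multiple of $(\ ,\ )_\ph$.

To find the scalar, take $V=V^{f\mu}$ and $V'=V^\mu$. Then all the spaces $K$ in the $\mu$-th term of \eqref{sum} equal $\C$. Up to a positive constant, the scalar is
\[\Omega_V(f\ph)\,\epsilon_\ph=c_{f\mu}\,\gamma_{f\mu}(f\la)\,\epsilon_\ph .\]
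The inner product on $V'$ and the element $\omega_{\ol{V'}}\in\ol{V'}\ot V'$ are the evaluation and coevaluation of a duality. Therefore $\epsilon_\ph$ is the inverse of the component of $\Omega_{\ol{V'}}$ in $\ol{K_{V'}(\ph^\dagger)}\ot K_{V'}(\ph)$. By \S\ref{conj}, the element $\Omega_{\ol{V'}}$ is the conjugate of $\Omega_{V'}$, up to the value at $\mu$ of a character $\zeta$ of $X_H/Q_H$. Lemma \ref{euler} for $H$ now gives
\[\epsilon_\ph^{-1}=\zeta(\mu)\,\ol{\Omega_{V'}(\ph^\dagger)}=\zeta(\mu)\,\ol{c^H_\mu}\,e_\mu(\la),\qquad e_\mu(\la)=\prod_{\beta(\mu)>0}\ \prod_{n=0}^{\beta(\mu)-1}(\beta(\la)-n),\]
where $\beta$ runs over the roots of $H^\vee$. Finally,
\[\gamma_{f\mu}(f\la)=\gamma^H_\mu(\la)\,\gamma^\q_\mu(\la),\qquad
\frac{\gamma^H_\mu(\la)}{e_\mu(\la)}=(-1)^{\sum_{\beta>0}\beta(\mu)}\,\frac{\delta(\la-\mu)}{\delta(\la)}.\]
This gives the formula. The sign is a character of $X_H/Q_H$, and $f(Q_H)\subset Q$. So the claim about $C_\mu/|C_\mu|$ follows from Lemma \ref{euler}.
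\end{proof}

\subsection{End of the proof}\label{end}
Every character of $X_H/Q_H$ is evaluation at a central element of $H$. Such an element acts on $A_f$ by an algebra automorphism that fixes $\g\oplus\h$. After composing $\rho$ with a suitable one, we have $C_\mu>0$ for all $\mu$.

Multiply the identity of Proposition \ref{main} by $\Lambda(\la,0)\,\delta(\la)\,\delta(-\la)$. For $m=\beta(\mu)>0$ one has
\[\Gamma(1-\beta(\la))\prod_{n=1}^m(n-\beta(\la))=\Gamma(1-\beta(\la)+m).\]
Since $\q$ is self-dual, this gives $\Lambda(\la,0)\gamma_\mu^\q(\la)=\Lambda(\la,\mu)$. We obtain a finite sum
\[(a,a')=\sum_{\mu\in X_H}C_\mu\int_{\operatorname{Re}\la=0}\Lambda(\la,\mu)\,\delta(\la-\mu)\,\delta(-\la)\,(a_\ph,a'_{\ph^\dagger})_\ph\,|d\la|.\]

Consider the $\mu$-th integrand on the strip $\operatorname{Re}\la\in[0,\frac12]\cdot\mu$. There the arguments of the gamma functions have real part at least $1$, and the pairing has no poles. So the integrand is holomorphic near the strip. The pairing is a continuous semialgebraic function on a closed semialgebraic set, so it grows at most polynomially. By hypothesis, the weights of $\q$ span the space of linear functions on $\ft^*_H$. Hence $\Lambda$ decays exponentially, by Stirling's formula.

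Cauchy's theorem in the direction $\mu$ now moves the contour to $\operatorname{Re}\la=\mu/2$. There $\ph^\dagger=\ph$ and $\la-\mu=-\bar\la$, so $\delta(\la-\mu)\delta(-\la)=|\delta(\la)|^2$. Also $\Lambda(\ph)>0$, since the factors for $\beta$ and $-\beta$ are complex conjugate. Absorbing the positive constants into the inner products, we get (ii).

By (ii), the form is Hermitian and nonnegative. If $(a,a)=0$, then $a_\ph=0$ for all tempered $\ph$, hence for all $\ph$. So $a=0$ by the injectivity of \eqref{cond}. The definition of the form gives $(a'\rho(x),a)=(a',xa)$, and complex conjugation gives the identity in (i).

For (iii) it remains to show that $A_f$ is dense in the direct integral. Fix $V$ and $V'$. By \eqref{cond}, the image of $B(V,V')$ contains, for each $\mu$ separately, all sections $d\,p\,e_k$. Here $p\in R^H_\mu$, and the $e_k$ form a basis of the $\mu$-th summand. Let $s$ be a square integrable section orthogonal to all of them. The function $(s,d\,e_k)\,\Lambda\,|\delta|^2$ of $\sigma$ is invariant under the stabilizer of $\mu$ in $W_H$, so all its moments vanish. By the Cauchy-Schwarz inequality it is integrable against $e^{\varepsilon|\sigma|}$ for small $\varepsilon>0$. Its Fourier transform is therefore analytic, and hence zero. Thus $s=0$ almost everywhere. \qed

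\section{Proof of Theorem \ref{D}}\label{sec5}

\subsection{Localization}
Let $s\in\Sigma$. By Lemma \ref{stalk}(i) and the faithfulness of $\kappa$, the right action of $s$ on $P_{V'}$ satisfies a monic equation over the left action of $Z_H$. The constant term of this equation divides an element of $\Sigma$. So $\Sigma$ acts invertibly on the right of $\Sigma^{-1}P_{V'}$, and hence on the right of every object of $\HC_H^\Sigma$. The same holds with the sides exchanged.

Thus $\HC^\Sigma_H$ is a monoidal category with unit $\Sigma^{-1}U\h$, and localization is tensoring with this unit on either side. In particular, its Drinfeld center consists of the objects of the center of $\HC_H$ that lie over $\HC_H^\Sigma$.

The map $f:\Gr_{H^\vee}\to\Gr_{G^\vee}$ is a closed embedding. The complex $f^!I_V$ is $!$-even, since each $O^H_\mu$ is a smooth subvariety of $O_\mu$. Define a functor $F:\HC_G\to\HC_H^\Sigma$, commuting with colimits, by
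\[F(P_V)=\Sigma^{-1}\bS(f^!I_V).\]

\begin{Lemma}\label{loc}
{\rm(i)} There is a natural isomorphism $\kappa F(P_V)\cong\Sigma^{-1}Z_H\ot_Z\kappa P_V$ of $(Z_H,Z)$-bimodules.

{\rm(ii)} Consider the $Z_H$-bimodules $\Sigma^{-1}\bH(\F)$ with $\F$ $!$-even, and their tensor products. Any map of $(Z_H,Z)$-bimodules between two of them is a map of $Z_H$-bimodules.
\end{Lemma}

\begin{proof}
The $H^\vee\times\mathbb G_m$-equivariant cohomology of $I_V$ at $\hbar=1$ is $Z_H\ot_Z\kappa P_V$. By \eqref{kap}, part (i) reduces to showing that $\Sigma$ kills the cohomology of $I_V$ on the complement of $\Gr_{H^\vee}$.

The Iwahori orbit of $t^\mu$ is, equivariantly for $T^\vee\times\mathbb G_m$, a product of affine root subgroups. A point outside $\Gr_{H^\vee}$ has a nonzero coordinate whose weight is $\beta-n\hbar$ with $\beta\in\mathrm{wt}(\q)$. Its stabilizer lies in the kernel of that weight. By the localization theorem, the cohomology of the complement is killed by a product of such linear forms. This proves (i).

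The bimodules in (ii) are free as left $\Sigma^{-1}Z_H$-modules, by Proposition \ref{S}(i). After extending the left scalars to $\Frac S$, they become direct sums of right characters $z\mapsto z(\la-\eta)$, $\eta\in X$, by the localization theorem. These characters are already pairwise distinct on $Z$, and (ii) follows.
\end{proof}

\subsection{A monoidal adjunction}

\begin{Proposition}\label{adj}
The functor $F$ is monoidal, and it is left adjoint to $\Theta_f:\HC_H^\Sigma\to\HC_G$. The latter functor is exact and conservative.
\end{Proposition}

\begin{proof}
Let $M=\Sigma^{-1}\bS(\F)$ with $\F$ $!$-even. Naturally in $P_V$ and $M$, we have
\begin{equation}\label{ad}
\begin{aligned}
\Hom(P_V,\Theta_fM)&=\Hom_{Z\bim}(\kappa P_V,\kappa M)\\
&=\Hom_{Z_H\bim}(\kappa FP_V,\kappa M)=\Hom(FP_V,M).
\end{aligned}
\end{equation}
The first equality follows from Propositions \ref{S}(iii) and \ref{comp}(i), and the second from Lemma \ref{loc}. For the third, Proposition \ref{S}(iii) gives $\Hom(P,M)=\Hom_{Z_H\bim}(\kappa P,\kappa M)$ for free $P$. This extends to all $P$, because $\kappa$ commutes with colimits.

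The left side of \eqref{ad} is right exact in $M$. Applying \eqref{ad} to a surjection $\Sigma^{-1}P_{V'}\to FP_V$, we see that the surjection splits. So $FP_V$ is compact and projective. The two ends of \eqref{ad} now commute with colimits in $M$, and they agree on the generators $\Sigma^{-1}P_{V'}$. This gives the adjunction and the exactness of $\Theta_f$.

For $V=V^\mu$, the orbit $O_\mu^H$ is open in the support of $f^!I_V$, since $\mu$ has maximal length among the weights of $V$. The restriction of $f^!I_V$ to this orbit is a shifted constant sheaf. So $FP_V$ surjects onto $\Sigma^{-1}\Delta^H_\mu$. Free bimodules have finite filtrations by the $\Delta_\mu^H$. Therefore the projective objects $FP_V$ generate $\HC_H^\Sigma$, and $\Theta_f$ is conservative.

Finally, Lemma \ref{loc}(i) gives isomorphisms of $(Z_H,Z)$-bimodules
\[\kappa FP_{V_1}\ot_{Z_H}\kappa FP_{V_2}\cong\Sigma^{-1}Z_H\ot_Z\kappa P_{V_1}\ot_Z\kappa P_{V_2}\cong\kappa F(P_{V_1}\ot_UP_{V_2}).\]
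They are natural, associative and unital. By Lemma \ref{loc}(ii), they are isomorphisms of $Z_H$-bimodules. Compact projective objects of $\HC^\Sigma_H$ are closed under tensor product, and $\kappa$ is monoidal and fully faithful on them. So these isomorphisms lift to a monoidal structure on $F$.
\end{proof}

\subsection{Drinfeld centers}
We use the following result \cite[Theorem F and \S1.2.3]{FLP}, whose last assertion rests on a theorem of Schauenburg \cite{Sc}. Let $F:\mathcal C\to\mathcal D$ be a monoidal functor between cocomplete abelian monoidal categories whose tensor products preserve colimits. Suppose that $F$ has a right adjoint $R$ which is conservative, preserves colimits, and satisfies the projection formula on both sides. Then:
\begin{itemize}
\item $R(\mathbf 1)$ is a commutative algebra in the center of $\mathcal C$;
\item $R$ identifies $\mathcal D$ with the monoidal category of $R(\mathbf 1)$-modules in $\mathcal C$;
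\item $R$ identifies the center of $\mathcal D$ with the braided category of local $R(\mathbf 1)$-modules in the center of $\mathcal C$.
\end{itemize}

Apply this to the adjunction of Proposition \ref{adj}. The projection formula holds for the dualizable objects $P_V$ \cite[Corollary 3.19]{FLP}. It then holds for all objects, since all the functors involved commute with colimits. By Proposition \ref{S}(ii) with $\mu=0$, we have $\Theta_f(\Sigma^{-1}U\h)=\mathbf A$. The center of $\HC_G$ is the category of equivariant $D(G)$-modules, and likewise for $H$ \cite[Lemma 3.8]{BFO}. This proves (ii), (iii) and the second assertion of (i).

An equivariant $D$-module $M$ is very central if and only if $U\ot_ZM^G\to M$ is bijective \cite[\S1.2]{GG}. This holds for $\mathbf A$, since $\mathbf A^G=\Sigma^{-1}Z_H$. \qed

\end{document}
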